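\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[left=1.2in,right=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\comi}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}}

\begin{document}

\title[Persistence of singularities for the Boltzmann equation]
{Persistence of singularities for the spatially inhomogeneous Boltzmann equation without cut-off}
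\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finite mass, energy and entropy do not imply the smoothing effect for the spatially inhomogeneous non-cutoff Boltzmann equation with hard potentials. On the torus, every compact set of upper box dimension less than two is the singular set of a solution throughout a time interval. The datum can be taken arbitrarily close to the Maxwellian in relative entropy, with Gaussian tails and without vacuum. For a point singularity the mass density can belong to any given $L^p$ with $p<3$. In the whole space, for $0<\gamma<1$, we construct a solution which is unbounded near the origin at every time. For $s<1/2$, and hence for all hard inverse power laws, these solutions are unique among admissible renormalized solutions, so their data have no smooth solution at all. The proof uses barriers adapted to a cold dense core that fast particles cannot penetrate, and an $L^1$ stability estimate with a degenerate weight.
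\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega$ be $\T^3$ or $\R^3$. We consider the Cauchy problem
\begin{equation}\label{bol}
\partial_tF+v\cdot\partial_xF=Q(F,F),\qquad F|_{t=0}=F_{\rm in},
\end{equation}
for a density $F(t,x,v)\geq0$ of particles with position $x\in\Omega$ and velocity $v\in\R^3$. The collision operator is
\[
Q(f,h)(v)=\int_{\R^3}\int_{\mathbb S^2}B(v-v_*,\sigma)\big(f'_*h'-f_*h\big)\,d\sigma\,dv_*,
\]
where primes and stars indicate evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
Let $\theta$ be the angle between $v-v_*$ and $\sigma$. We assume that $B$ is supported in $\theta\leq\pi/2$, and that there
\begin{equation}\label{kern}
B=|v-v_*|^\gamma b(\cos\theta),\qquad \sin\theta\,b(\cos\theta)\approx\theta^{-1-2s},\qquad 0<\gamma\leq1,\quad 0<s<1 .
\end{equation}
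The hard inverse power laws correspond to $\gamma=1-4s$ with $0<s<1/4$.

The singularity at $\theta=0$ makes $Q$ a diffusion of order $2s$ in velocity \cite{ADVW}. In the spatially homogeneous case this is enough to regularize solutions that satisfy only the physical bounds. For hard potentials, weak solutions with finite mass, energy and entropy are smooth at positive times, by Alexandre-Morimoto-Ukai-Xu-Yang \cite{AMUXY}. For Maxwellian molecules Barbaroux-Hundertmark-Ried-Vugalter \cite{BHRV} proved that they lie in a Gevrey class.

In the inhomogeneous case the theorems on $C^\infty$ or Gevrey smoothing need more. Chen-Hu-Li-Zhan \cite{CHLZ} proved that small $H^2$ fluctuations around the Maxwellian enter the Gevrey class of index $(1+2s)/2s$. Duan-Li-Liu \cite{DLL} lowered the regularity required, and Chen-Li-Xu \cite{CLX} reached the index $\max\{1,1/2s\}$. Far from equilibrium, Imbert-Silvestre \cite{IS} obtained $C^\infty$ estimates when the mass, energy and entropy densities are bounded pointwise and there is no vacuum. See Fern\'andez-Real, Ros-Oton and Weidner \cite{FRW} for other macroscopic conditions. Under the physical bounds alone, Alexandre-Villani \cite{AV} constructed global renormalized solutions and proved that sequences of them become strongly compact. It is asked in \cite{CHLZ} how little regularity suffices to start the smoothing, and whether weak solutions with only finite mass, energy and entropy are regularized.

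We answer the second question in the negative. The obstructions to regularity that we know of concern other kernels. He-Ji \cite{HJ} showed that the smoothing is limited for soft potentials and data with slow decay in velocity. Singularities have been produced from smooth data when $\gamma>\sqrt3$, for the Landau equation in \cite{BCG} and for the non-cutoff Boltzmann equation in \cite{VH}. For hard spheres, which have no angular singularity, the preprint \cite{OAI} obtains non-uniqueness from a finite-entropy datum. The singularities constructed below occur for the physical hard potentials, at finite position and zero velocity.

Our data are explicit local Maxwellians. Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $0<\alpha<1$. Let $\rho_0:\Omega\to[1,+\infty]$ be equal to $1$ outside a compact set, and suppose that
\begin{equation}\label{rho}
\rho_0^{-\alpha}\ \text{is Lipschitz with constant }L,\qquad \rho_0\log\rho_0\in L^1(\Omega).
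\end{equation}
Put
\begin{equation}\label{data}
c=\rho_0^{-1/\gamma},\qquad \Sigma=\{c=0\},\qquad M(x,v)=c(x)^{-3-\gamma}\mu\big(v/c(x)\big).
\end{equation}
Then $\Sigma$ is a compact null set, and $M$ has density $\rho_0$ and temperature $c^2$. The model case is $\rho_0=\max\{1,(r/|x|)^k\}$ with $1<k<3$ and $\alpha=1/k$.

Write $D=\partial_t+v\cdot\partial_x$. Let $Q_\eta$ be the collision operator with kernel $B_\eta=B\one_{\theta\geq\eta}$. For a function $\varphi$ of the velocity set
\[
\mathcal A_\eta\varphi=\frac12\int_{\mathbb S^2}B_\eta\,(\varphi'+\varphi'_*-\varphi-\varphi_*)\,d\sigma,\qquad \mathcal A\varphi=\lim_{\eta\to0}\mathcal A_\eta\varphi .
\]
A \emph{weak solution} solves \eqref{bol} in the sense of distributions, with $\int Q(F,F)\varphi\,dv$ defined as $\iint FF_*\mathcal A\varphi\,dv\,dv_*$. Uniqueness will be proved in the following class, which imposes no pointwise bound.

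\begin{definition}\label{adm}
Let $s<1/2$. A nonnegative $F\in L^\infty_{\rm loc}\big([0,T);L^1(\comi v^2dx\,dv)\big)$ is an \emph{admissible solution} with datum $F_{\rm in}\in L^1(\comi v^2dx\,dv)$ if the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\partial_t\int F\,dv+\operatorname{div}_x\int vF\,dv=0$, with initial value $\int F_{\rm in}\,dv$.
\item $\iint F(t)|v|^2\leq\iint F_{\rm in}|v|^2$ for almost every $t$.
\item For every smooth concave nondecreasing $\beta$ that vanishes at $0$ and is eventually constant, and every $0\leq\zeta\in C_c^\infty([0,T)\times\Omega\times\R^3)$,
\begin{equation}\label{ren}
-\iiint\beta(F)D\zeta-\iint\beta(F_{\rm in})\zeta|_{t=0}\geq\lim_{\eta\to0}\iiint\beta'(F)Q_\eta(F,F)\zeta .
\end{equation}
\end{enumerate}
\end{definition}

Condition (c) is the renormalized inequality with defect measure of \cite{AV}; see Appendix \ref{app}. The solutions constructed in \cite{AV} inherit (a) and (b) from their approximations. A solution that is smooth and rapidly decreasing for $t>0$, and attains its datum in $L^1(\comi v^2dx\,dv)$, is also admissible.

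\begin{theorem}\label{torus}
Let $\Omega=\T^3$ and assume \eqref{kern} and \eqref{rho}. There is $T>0$, depending only on $B$, $\alpha$ and $L$, with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The datum $M$ has a weak solution $G$ on $[0,T)$ which conserves mass, momentum and energy locally. For every $t\in[0,T)$ and $q\geq8$,
\begin{equation}\label{two}
\tfrac12M(x,v)\one_{|v|\leq c(x)}\leq G(t,x,v)\leq C_q\,c(x)^{-3-\gamma}\comi{v/c(x)}^{-q}.
\end{equation}
In particular $\int G(t,x,v)\,dv\approx\rho_0(x)$, and the points near which $G(t)$ is unbounded are exactly those of $\Sigma\times\{0\}$.
\item If $s<1/2$, then $G$ is locally Lipschitz for $x\notin\Sigma$, and it is the only admissible solution with datum $M$. More generally, every admissible solution $F$ satisfies, for almost every $t<T$,
\begin{equation}\label{stab}
\iint|F(t)-G(t)|\,(|v|^2+c^2)\,dx\,dv\leq C\iint|F_{\rm in}-G(0)|\,(|v|^2+c^2)\,dx\,dv .
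\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\eps>0$. In each of the following three statements the datum equals $\mu$ outside the $\eps$-neighbourhood of $\Sigma$, and its entropy relative to $\mu$ is less than $\eps$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Every compact subset of $\T^3$ of upper box dimension less than $2$ occurs as $\Sigma$ in Theorem \ref{torus}.
\item Given $p<3$, there is such a solution with $\Sigma=\{0\}$ whose mass density is bounded below and lies in $L^\infty_tL^p_x$, and whose momentum and energy densities are bounded.
\item There is such a solution for which no $G(t)$, $0\leq t<T$, belongs to $L^p_{\rm loc}$ for any $p>1$, or to $W^{r,1}_{\rm loc}$ for any $r>0$.
\end{enumerate}
\end{corollary}

In an expanding gas the singularity can last forever.

\begin{theorem}\label{whole}
Let $\Omega=\R^3$ and assume \eqref{kern} and \eqref{rho} with $\alpha<1/(2+\gamma)$. Let $\xi\in C_c^\infty(\R^3;[0,1])$ be equal to $1$ near the closure of $\{\rho_0>1\}$. For every large $H$ the datum $\xi(x)M(x,v-Hx)$ has a global weak solution $\widetilde G$, which conserves mass, momentum and energy locally. For all $t\geq0$ and $q\geq8$,
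\[
\tfrac12M(y,V)\one_{\xi(y)=1,\ |V|\leq c(y)}\leq\widetilde G(t,x,v)\leq C_q\,c(y)^{-3-\gamma}\comi{V/c(y)}^{-q},
\]
where $y=x/(1+Ht)$ and $V=(1+Ht)v-Hx$. If $s<1/2$, this is the only admissible solution, condition (b) being imposed with $|V|^2$ in place of $|v|^2$.
\end{theorem}

\begin{remark}
For $\gamma<1$ we may take $\rho_0=\max\{1,|x|^{-k}\}$ with $2+\gamma<k<3$. The datum has finite mass, energy and entropy, and $\widetilde G(t)$ is unbounded near $(x,v)=(0,0)$ for every $t\geq0$. The weight $|V|^2$ is a nonnegative collision invariant which is constant along free trajectories. The corresponding inequality therefore passes to weak limits just as the energy inequality does.
\end{remark}

\begin{remark}
The scaling $F\mapsto\lambda F(\lambda t,\lambda x,v)$ preserves the equation and the $L^3$ norm of the mass density. Corollary \ref{cor}(ii) shows that smoothing fails for every exponent below this critical one. Moreover $T$ is uniform over the smooth $\rho_0$ with given $\alpha$ and $L$. Hence, even for smooth data, no $L^p$ norm with $p>1$ at a small positive time is controlled by the mass, energy and entropy.
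\end{remark}

\begin{remark}
Our results do not cover $\gamma\leq0$, and they do not decide whether smooth data can blow up. On the torus we do not know whether a solution with small relative entropy can stay singular for all time.
\end{remark}

The mechanism is as follows. Particles of the core collide with each other at the rate $\rho_0c^\gamma=1$, so the core evolves slowly although it is very dense. This is where $\gamma>0$ is used. A particle of speed one coming from the warm gas undergoes about $\rho_0$ collisions per unit length. Since $\rho_0\gtrsim\operatorname{dist}(x,\Sigma)^{-1/\alpha}$ is not integrable along any path to $\Sigma$, this particle is slowed down on the way. The outer layers thus protect the inner ones from heating.

Section \ref{seccol} contains pointwise estimates for the collision operator. Sections \ref{secbar} and \ref{seclim} construct the solution. Section \ref{secuni} proves uniqueness and the main results.

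\medskip
\noindent{\bf Notations}. We write $\comi v=(1+|v|^2)^{1/2}$ and $\norm h_{L^1_2}=\int|h|\comi v^2dv$. The gain and loss parts of $Q_\eta$ are $Q_\eta^\pm$, and always $0<\eta\leq1/2$. Constants denoted by $C$ are independent of $\eta$.

\section{Pointwise estimates for the collision operator}\label{seccol}

\subsection{Some facts on the Carleman representation}
Put $d\nu=\one_{[\eta,\pi/2]}\sin\theta\,b(\cos\theta)\,d\theta$. Given $v$ and $u$, we write $r=|v-u|$ and let $e$ run over the unit circle orthogonal to $v-u$. Then
\begin{align}
Q^+_\eta(f,h)(v)&=\iiint f(u)\,r^\gamma\cos^{-3-\gamma}\tfrac\theta2\ h\big(v+r\tan\tfrac\theta2\,e\big)\,de\,d\nu\,du,\label{car1}\\
Q^+_\eta(f,h)(v)&=\iiint h(u)\,r^\gamma\sin^{-3-\gamma}\tfrac\theta2\ f\big(v+r\cot\tfrac\theta2\,e\big)\,de\,d\nu\,du,\label{car2}\\
Q^-_\eta(f,h)(v)&=\iiint f(u)\,r^\gamma\,h(v)\,de\,d\nu\,du.\label{car3}
\end{align}
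These follow from Carleman's change of variables (see \cite{Sil}). Let $u$ be one of $v'_*$, $v'$, and write the other as $v+y$ with $y\perp v-u$. Then $d\sigma\,dv_*=4(r|v-v_*|)^{-1}dy\,du$. For $u=v'_*$ we have $r=|v-v_*|\cos\frac\theta2$ and $|y|=r\tan\frac\theta2$, and polar coordinates in $y$ give \eqref{car1}. For $u=v'$ sine and cosine are exchanged, which gives \eqref{car2}. The jump $|v'-v|$ equals $r\tan\frac\theta2$ in \eqref{car1} and $r\sin\frac\theta2$ in \eqref{car3}.

We always have $\int\theta^2d\nu\leq C$. If $s<1/2$ and $|y|\approx r\theta$, then for every $\varrho>0$
\begin{equation}\label{jump}
\int|y|\one_{|y|\leq\varrho}\,d\nu\leq Cr^{2s}\varrho^{1-2s},\qquad\int\one_{|y|>\varrho}\,d\nu\leq C(r/\varrho)^{2s}.
\end{equation}

\subsection{Estimates at a contact point}
Imbert-Mouhot-Silvestre \cite{IMS} showed that $Q$ has a good sign at a large velocity where the solution touches a polynomial barrier; see also Golding-Henderson-Silvestre \cite{GHS}. We need a bilinear version of this fact, uniform in the cut-off, and we prove it directly.

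Let $m\geq8$, $\lambda\in\{0,1\}$ and $g(u)=(\lambda+|u|^2)^{-m/2}$. Fix $v$ with $R=(\lambda+|v|^2)^{1/2}\geq1$, so that $R\leq\comi v\leq\sqrt2R$. Put
\[
\K=\{u:\ \lambda+|u|^2\leq\delta^2R^2\},
\]
where $\delta\in(0,1/4)$ depends only on $m$ and is chosen in the next proof.

\begin{lemma}\label{contact}
Let $f,h$ be continuous and rapidly decreasing, with $0\leq f\leq A\comi\cdot^{-8}$. Suppose that $h\leq Ng$ everywhere and $h(v)=Ng(v)$, for some $N>0$. Then, at the point $v$,
\begin{equation}\label{cont}
Q_\eta(f,h)-Q^+_\eta(f,h\one_\K)+Q^+_\eta(h,f\one_\K)\leq\Big(C-a_0\comi v^\gamma\int_{|u|\leq1}f\,du\Big)h(v).
\end{equation}
Here $a_0>0$ depends only on $B$, and $C$ only on $B,m,A$. If $h=f$, the left-hand side is $Q_\eta(f,f)$.
\end{lemma}

\begin{proof}
Write $y=r\tan\frac\theta2\,e$ and $\tilde y=r\cot\frac\theta2\,e$. By \eqref{car1}--\eqref{car3}, the left-hand side is at most $N(S_1+S_2)$, where
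\begin{align*}
S_1&=\int_\K f(u)r^\gamma\iint\Big[\frac{g(v+y)}{\cos^{3+\gamma}\frac\theta2}+\frac{g(v+\tilde y)}{\sin^{3+\gamma}\frac\theta2}-g(v)\Big]de\,d\nu\,du,\\
S_2&=\int_{\K^c}f(u)r^\gamma\iint\Big[\frac{(g\one_{\K^c})(v+y)}{\cos^{3+\gamma}\frac\theta2}-g(v)\Big]de\,d\nu\,du.
\end{align*}

\step{Estimate on $S_1$}. Let $u\in\K$ and $t>0$. Since $v\cdot e=u\cdot e$,
\begin{equation}\label{geom}
\lambda+|v+rte|^2=R^2(1+t^2)(1+X),\qquad X=\frac{(r^2-R^2)t^2+2rt\,u\cdot e}{R^2(1+t^2)} .
\end{equation}
We have $|r^2-R^2|\leq3\delta R^2$ and $|u|\leq\delta R$. So $|X|\leq C\delta\min\{1,t\}$, and the mean of $X$ in $e$ is at most $3\delta\min\{1,t^2\}$ in absolute value. For small $\delta$ it follows that $|X|\leq1/2$, and that the mean of $(1+X)^{-m/2}$ is at most $1+C_m\delta\min\{1,t^2\}$.

Take $t=\tan\frac\theta2$ and $t=\cot\frac\theta2$, and note that $m-3-\gamma\geq4$. The mean in $e$ of the bracket in $S_1$ is then at most
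\[
g(v)\Big(\cos^4\tfrac\theta2+\sin^4\tfrac\theta2-1+C_m\delta\theta^2\Big)=g(v)\Big(-\tfrac12\sin^2\theta+C_m\delta\theta^2\Big)\leq-\tfrac14g(v)\sin^2\theta ,
\]
provided $\delta$ is small enough. In particular $S_1\leq0$. If $\delta^2R^2\geq2$, then $\K$ contains the unit ball, on which $r\geq R/2$. In that case $S_1\leq-a_0g(v)\comi v^\gamma\int_{|u|\leq1}f$. If $\delta^2R^2<2$, the negative term in \eqref{cont} is bounded and can be absorbed in $C$.

\step{Estimate on $S_2$}. If $|y|\leq R/2$, then $v+y\notin\K$. We use Taylor's formula, whose linear term has mean zero in $e$. If $|y|>R/2$, we use $g\one_{\K^c}\leq\delta^{-m}g(v)\leq Cg(v)|y|^2/R^2$. In both cases the mean of the bracket is at most $Cg(v)\theta^2(1+r^2)$. On $\K^c$ we have $r\leq C\comi u$. Hence
\[
S_2\leq Cg(v)\int f(u)\comi u^{\gamma+2}du\leq Cg(v).\qedhere
\]
\end{proof}

The next lemma bounds the remaining part of the linearized operator $Q_\eta(f,h)+Q_\eta(h,f)$.

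\begin{lemma}\label{rest}
Let $s<1/2$ and $k_0=2/(1-2s)$. Let $\omega=\min\{\comi\cdot^{-8},\Lambda|\cdot|^{-m'}\}$, where $\Lambda\geq1$ and $m'\geq8$. Suppose that $0\leq f\leq A\comi\cdot^{-k_0}\omega$ and $|h|+|\nabla f|\leq N\omega$, with $N\geq1$. Then, at the point $v$,
\[
\big|Q^+_\eta(f,h\one_\K)\big|+\big|Q_\eta(h,f)-Q^+_\eta(h,f\one_\K)\big|\leq CN^2\omega(v),
\]
where $C$ does not depend on $\Lambda$, $N$ or $v$.
\end{lemma}

\begin{proof}
Put $\bar f=\comi v^{-k_0}\omega(v)$. Since $\comi\cdot^8\omega\approx\min\{1,\Lambda\comi\cdot^{8-m'}\}$, we have
\begin{equation}\label{slow}
\omega(z)\leq C\frac{\comi v^8}{\comi z^8}\,\omega(v)\quad\text{and}\quad f(z)\leq C\frac{\comi v^8}{\comi z^8}\,\bar f\qquad\text{if }\comi z\geq\frac\delta2\comi v .
\end{equation}
This applies to every $z\notin\K$.

For $u\in\K$, \eqref{geom} gives $\comi{v+\tilde y}\geq\comi v/(2\sin\frac\theta2)$. Hence $f(v+\tilde y)\leq C\bar f\sin^8\frac\theta2$. By \eqref{car2}, the first term is at most $CN\comi v^\gamma\bar f\leq CN\omega(v)$.

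By \eqref{car1} and \eqref{car3}, the second term is at most
\[
\iiint|h(u)|r^\gamma\Big|\cos^{-3-\gamma}\tfrac\theta2\,(f\one_{\K^c})(v+y)-f(v)\Big|\,de\,d\nu\,du .
\]
Let $\varrho=\frac12\comi v^{-k_0}$. If $|y|\leq\varrho$, then $v+y\notin\K$, and by \eqref{slow} the difference is at most $C\theta^2\bar f+CN\omega(v)|y|$. If $|y|>\varrho$, it is at most $C\bar f$. Using \eqref{jump} and $\gamma+2s<2$, we obtain the bound
\[
CN\comi v^2\big(N\omega(v)\varrho^{1-2s}+\bar f\varrho^{-2s}\big)\leq CN^2\omega(v).\qedhere
\]
\end{proof}

\section{Barriers around the cold core}\label{secbar}

To treat both main theorems at once we consider
\begin{equation}\label{kap}
DG=\kappa(t)Q(G,G),\qquad G|_{t=0}=\xi M .
\end{equation}
Here $\xi=1$ if $\Omega=\T^3$, and $\xi$ is as in Theorem \ref{whole} if $\Omega=\R^3$. The function $\kappa:[0,T)\to(0,1]$ is continuous. Fix $\vartheta\in(\alpha,1)$ and put
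\[
E(t)=\kappa(t)^{-\vartheta/(1-\vartheta)}\geq1 .
\]
This section and the next prove the following result.

\begin{theorem}\label{gen}
There is $T_0\in(0,1]$, depending only on $B,\alpha,\vartheta,L,\xi$, such that the following holds if $\int_0^TE\,dt\leq T_0$. Problem \eqref{kap} has a weak solution $G\geq0$ on $[0,T)$ which conserves mass, momentum and energy, locally and globally. It satisfies the upper bound in \eqref{two} everywhere, and the lower bound where $\xi=1$. If $s<1/2$, then also
\begin{equation}\label{lip}
|\nabla_{x,v}G|\leq Cc^{-4-\gamma}\comi{v/c}^{-8}\qquad\text{for }x\notin\Sigma .
\end{equation}
\end{theorem}

\subsection{The approximate problem}
Let $d=\rho_0^{-\alpha}=c^{\alpha\gamma}$, and let $\phi_\eta$ be a mollifier supported in the ball of radius $\eta$. Put $d_\eta=(1-\eta)\,d*\phi_\eta+\eta$ and $c_\eta=d_\eta^{1/(\alpha\gamma)}$. Then $c_\eta$ is smooth, bounded below and at most $1$, and $c_\eta\to c$ uniformly. Moreover
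\begin{equation}\label{ceta}
|\nabla\log c_\eta|\leq Cc_\eta^{-\alpha\gamma},\qquad|\nabla c_\eta|\leq C,\qquad c_\eta\geq c/C .
\end{equation}
The last bound holds because $d_\eta\geq\max\{\eta,(d-L\eta)/2\}$. For small $\eta$, $\nabla c_\eta$ vanishes wherever $\xi\neq1$.

Let $F=F^\eta\geq0$ solve
\begin{equation}\label{appr}
DF+\eta\comi v^2F=\kappa\,Q_\eta(F,F),\qquad F|_{t=0}=\xi c_\eta^{-3-\gamma}\mu(v/c_\eta).
\end{equation}
By Lemma \ref{local}, $F$ is $C^1$, it is rapidly decreasing together with its first derivatives, and it exists as long as $\sup\comi v^8F$ stays finite.

In the rest of this section we write $c$ for $c_\eta$. At a given point $(t,x)$ we use the variables
\begin{equation}\label{resc}
w=v/c,\qquad f(w)=c^{3+\gamma}F(t,x,cw).
\end{equation}
By the homogeneity of the kernel, $Q_\eta(F,F)(v)=c^{-3-\gamma}Q_\eta(f,f)(w)$.

\subsection{The barriers}
Let $\ell=1+1/((\vartheta-\alpha)\gamma)$. For $p\in\{3+\gamma,4+\gamma\}$ and $q\geq8$ define
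\[
W_{p,q}=\min\{W^{\rm I},W^{\rm II}\},\qquad W^{\rm I}=c^{-p}\comi{v/c}^{-q},\qquad W^{\rm II}=|v|^{-\ell q}.
\]
The branch $W^{\rm I}$ describes the core and the particles slowed down in it. The branch $W^{\rm II}$ does not depend on $x$ and accounts for very fast particles. We call a branch \emph{active} at a point where it attains the minimum.

\begin{lemma}\label{transport}
Where $W^{\rm II}$ is active, $|w|\geq|v|\geq1$. For every $a>0$, an active branch $W$ satisfies
\begin{equation}\label{tr}
|v\cdot\partial_x\log W|\leq a\,\kappa\comi w^\gamma\one_{\xi=1}+C_{a,q}E .
\end{equation}
\end{lemma}

\begin{proof}
We have $W^{\rm I}=c^{q-p}(c^2+|v|^2)^{-q/2}\leq|v|^{-q}$, which gives the first claim. The left-hand side of \eqref{tr} vanishes if $W=W^{\rm II}$ or if $\xi\neq1$.

Suppose that $W^{\rm I}$ is active. If $|v|\geq1$, then $|v|^{(\ell-1)q}\leq2^{q/2}c^{-q}$. Thus in all cases $\max\{1,|v|\}\leq2c^{-(\vartheta-\alpha)\gamma}$. By \eqref{ceta},
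\[
|v\cdot\partial_x\log W^{\rm I}|\leq Cq|v|c^{-\alpha\gamma}=Cq\,|w|^{\vartheta\gamma}\,|v|^{1-\vartheta\gamma}c^{(\vartheta-\alpha)\gamma}\leq Cq|w|^{\vartheta\gamma}.
\]
Young's inequality now gives \eqref{tr}.
\end{proof}

\begin{proposition}\label{bounds}
If $T_0$ is small enough, then $F$ exists on $[0,T)$ and $F\leq C_qW_{3+\gamma,q}$ for every $q\geq8$. Moreover $f\geq\mu/2$ for $|w|\leq1$ wherever $\xi=1$.
\end{proposition}

\begin{proof}
Since $\mu$ is Gaussian and $c\leq1$, we have $F(0)<A_qW_{3+\gamma,q}$ with $A_q$ independent of $\eta$. Consider the largest time interval starting at $0$ on which $F$ exists and
\begin{equation}\label{boot}
f\leq3A_8\comi w^{-8},\qquad f\geq\tfrac14\mu\,\one_{|w|\leq1}\one_{\xi=1}.
\end{equation}
We prove the stated bounds on this interval. They improve \eqref{boot}, so by continuity and Lemma \ref{local} the interval is $[0,T)$.

\step{Step 1 (Upper bound)}. Let $N(t)=A_q\exp\big(C_*\int_0^tE\big)$. We claim that $F<NW_{3+\gamma,q}$ if $C_*$ is large. Otherwise, by the rapid decay of $F$, there is a first time of contact and a contact point $(t,x,v)$. Let $W$ be a branch active there. Then $F\leq NW$ up to time $t$, with equality at $(t,x,v)$. Hence, at this point,
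\[
DF\geq\big(C_*E+v\cdot\partial_x\log W\big)F .
\]
As a function of $w$, the branch $W$ is a multiple of $\comi w^{-q}$ or of $|w|^{-\ell q}$. In the second case $|w|\geq1$. So Lemma \ref{contact} applies with $h=f$. Together with \eqref{appr} and \eqref{boot}, it gives
\[
DF\leq\kappa\big(C-a\comi w^\gamma\one_{\xi=1}\big)F,\qquad a=\frac{a_0}4\int_{|w|\leq1}\mu\,dw .
\]
By \eqref{tr}, these two inequalities are incompatible when $C_*$ is large, depending on $q$ but not on $\eta$. This proves the claim. For $q=8$ and $T_0$ small it gives $f\leq2A_8\comi w^{-8}$.

\step{Step 2 (Lower bound)}. Choose $\psi\in C_c^\infty(\{|w|<2\})$ with $0\leq\psi\leq\mu$ and $\psi=\mu$ on the unit ball. For $\eps>0$ put
\[
\Psi=c^{-3-\gamma}\big(\xi\,\psi(v/c)-C_1t-\eps\big).
\]
Initially $F>\Psi$. Suppose that there is a first contact. Since $F\geq0$, it occurs with $x\in\operatorname{supp}\xi$ and $|w|\leq2$, and the bracket in $\Psi$ lies in $[0,1]$ there. As $|v||\nabla\log c|\leq2|\nabla c|\leq C$, at this point
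\[
DF\leq D\Psi\leq(C-C_1)c^{-3-\gamma}.
\]
On the other hand, $f(w+y)-f(w)\geq\xi\,(\psi(w+y)-\psi(w))$ for all $y$. We use \eqref{car1} and \eqref{car3}, the inequality $\cos^{-3-\gamma}\frac\theta2\geq1$, and Taylor's formula. They give
\[
Q_\eta(f,f)(w)\geq-C\int f(u)|w-u|^{\gamma+2}du\geq-C .
\]
Therefore $DF\geq-Cc^{-3-\gamma}$, a contradiction for large $C_1$. Letting $\eps\to0$ we get $f\geq\xi\psi-C_1t$. Since $T\leq T_0$, this is the stated lower bound when $T_0$ is small.
\end{proof}

\begin{proposition}\label{grad}
If $s<1/2$ and $T_0$ is small enough, then $|\nabla_{x,v}F|\leq CW_{4+\gamma,8}$ on $[0,T)$.
\end{proposition}

\begin{proof}
At a given $x$ put $\omega(w)=c^{4+\gamma}W_{4+\gamma,8}(x,cw)$. This is a weight as in Lemma \ref{rest}, with $m'=8\ell$ and $\Lambda=c^{4+\gamma-8\ell}\geq1$. We first check that
\begin{equation}\label{fw}
f\leq C\comi w^{-k_0}\omega .
\end{equation}
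Where $\omega=\comi w^{-8}$, this follows from Proposition \ref{bounds}. Elsewhere $\omega=c^{4+\gamma}|v|^{-8\ell}$ and $|v|\geq1$, so $\comi w^{-1}\leq c$. The geometric mean of the two branches of $W_{3+\gamma,q}$ gives $f\leq C\comi w^{-q/2}|v|^{-\ell q/2}$. Taking $q=2k_0+16$ yields \eqref{fw}.

Let $Z$ be any of the functions $\pm\partial_{x_j}F$, $\pm\partial_{v_j}F$. Since $Q_\eta$ commutes with translations in velocity,
\begin{equation}\label{eqz}
DZ+\eta\comi v^2Z\leq\kappa\big(Q_\eta(F,Z)+Q_\eta(Z,F)\big)+|\nabla_xF|+2|v|F .
\end{equation}
By \eqref{ceta}, initially $Z<N_0W_{4+\gamma,8}$, with $N_0\geq1$ independent of $\eta$. Let $N$ solve $N'=C_*EN^2$ with $N(0)=N_0$.

Suppose that there is a first time at which one of the functions $Z$ touches $NW_{4+\gamma,8}$. Let $W$ be a branch active at the contact point. There
\[
DZ\geq\big(C_*EN+v\cdot\partial_x\log W\big)Z .
\]
Put $h(w)=c^{4+\gamma}Z(t,x,cw)$. Then $|h|+|\nabla f|\leq3N\omega$. Adding the bounds of Lemmas \ref{contact} and \ref{rest}, with the same set $\K$, we obtain at the contact point
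\[
Q_\eta(f,h)+Q_\eta(h,f)\leq\big(CN-a\comi w^\gamma\one_{\xi=1}\big)h .
\]
The last two terms of \eqref{eqz} are at most $CZ$ there, by the definition of the first contact and by \eqref{fw}. Thus $DZ\leq(CN-a\kappa\comi w^\gamma\one_{\xi=1})Z$. By \eqref{tr} this is a contradiction for large $C_*$. Finally, $N\leq2N_0$ on $[0,T)$ if $2C_*N_0T_0\leq1$.
\end{proof}

\section{Construction of the singular solution}\label{seclim}

From now on $c$ again denotes the function in \eqref{data}.

\begin{proof}[Proof of Theorem \ref{gen}]
For $x$ in a compact subset of $\Omega\setminus\Sigma$, the functions $F^\eta$ are bounded and rapidly decreasing in $v$, uniformly in $\eta$. A subsequence converges weakly-$*$, locally in $[0,T)\times(\Omega\setminus\Sigma)\times\R^3$, to a function $G\geq0$. The bounds of Propositions \ref{bounds} and \ref{grad} pass to the limit.

Let $\varphi(v)$ be $C^2$ with bounded Hessian. Taylor's formula and integration in the azimuth show that $\mathcal A\varphi$ is continuous and that
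\begin{equation}\label{aphi}
|\mathcal A_\eta\varphi|+\eta^{2s-2}|\mathcal A_\eta\varphi-\mathcal A\varphi|\leq C\norm{\nabla^2\varphi}_{L^\infty}|v-v_*|^{\gamma+2}.
\end{equation}
By Proposition \ref{bounds} and \eqref{ceta}, at every $(t,x)$,
\begin{equation}\label{dom}
\iint F^\eta F^\eta_*|v-v_*|^{\gamma+2}dv\,dv_*\leq Cc_\eta^{2-\gamma}\leq C,\qquad\int F^\eta\comi v^3dv\leq C\rho_0 .
\end{equation}
So away from $\Sigma$, $F^\eta$ is locally bounded in $L^2$ and $DF^\eta$ is locally bounded in $L^2_{t,x}H^{-4}_v$. Under these two conditions the velocity averaging lemma \cite{DLM} states that $\int F^\eta\chi\,dv$ is relatively compact in $L^2_{\rm loc}$ for every $\chi\in C_c^\infty(\R^3)$. On compact sets, $\mathcal A\varphi$ is a uniform limit of finite sums of products $\chi_1(v)\chi_2(v_*)$. Large velocities are controlled by the uniform decay. Hence the collision term converges in the sense of distributions away from $\Sigma$.

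By \eqref{dom}, a neighbourhood of $\Sigma$ of small measure contributes little to each term of the weak formulation, uniformly in $\eta$. The absorption term tends to zero, and the data converge in $L^1$. Thus $G$ is a weak solution on all of $\Omega$. It is weakly continuous in time, so the bounds hold for every $t$.

We now approximate $1$, $v$ and $|v|^2$ by compactly supported functions with uniformly bounded Hessians. By \eqref{aphi}, \eqref{dom} and dominated convergence, $G$ satisfies the local conservation laws. The mass and energy of $F^\eta$ do not increase, so those of $G$ are bounded. If $\Omega=\R^3$, splitting at $\comi v=R^{1/2}$ and using the upper bound with $q=12$ gives
\begin{equation}\label{far}
\frac1R\int_{|x|\leq2R}\int G\comi v^3dv\,dx\leq CR^{-1/2}\qquad\text{for large }R .
\end{equation}
The global conservation laws follow.
\end{proof}

\begin{remark}\label{strong}
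Let $s<1/2$. By \eqref{lip} and \eqref{jump}, $Q_\eta(G,G)\to Q(G,G)$ locally boundedly away from $\Sigma$. There $G$ is locally Lipschitz in $(t,x,v)$ and solves \eqref{kap} almost everywhere. So \eqref{ren}, with the factor $\kappa$ on the right, holds with equality for test functions supported away from $\Sigma$.

For a general $\zeta$, apply this to $\zeta\min\{1,(d/r-1)_+\}$ and let $r\to0$. The derivative of the cut-off contributes at most $Cr^{-1}|\{d\leq2r\}|\leq Cr^{1/\alpha-1}$, which tends to zero. The collision term converges by the decomposition \eqref{dec}. Hence $G$ is admissible.
\end{remark}

\section{Uniqueness and proof of the main results}\label{secuni}

In this section $s<1/2$, except in the last three proofs. Admissible solutions of \eqref{kap} are defined as in Definition \ref{adm}, with the factor $\kappa$ in \eqref{ren}.

\begin{theorem}\label{uniq}
Let $G$ be the solution of Theorem \ref{gen}. Then \eqref{stab} holds for every admissible solution $F$ of $DF=\kappa Q(F,F)$.
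\end{theorem}

We estimate only the deficit $(G-F)_+$, which is bounded by $G$. The excess is then recovered from the conservation laws. The main step is an estimate in the velocity variable. For large jumps it uses the cancellation familiar from the $L^1$ theory of the homogeneous cut-off equation \cite{DB}.

\begin{lemma}\label{kato}
Let $g\geq0$ satisfy $g+|\nabla g|\leq A\comi v^{-8}$, and let $0\leq f\in L^1_2$. Let $j$ be smooth and convex, with $j=0$ on $(-\infty,\eps/2]$ and $j'=1$ on $[\eps,\infty)$. Then
\begin{multline*}
\int j'(g-f)\big[Q_\eta(g,g)-Q_\eta(f,f)\big]\comi v^2dv\\
\leq C\norm{f-g}_{L^1_2}+C\big(1+\norm f_{L^1_2}\big)\int\min\{\eps,g\}\comi v^4dv,
\end{multline*}
where $C$ depends only on $A$ and $B$.
\end{lemma}

\begin{proof}
Put $h=g-f$, $\chi=j'(h)\in[0,1]$, $\varphi=\comi v^2$ and $n=\min\{f,g\}$. Then $g=n+h_+$ and $f=n+h_-$. Split $B_\eta=B_1+B_2$ according to $|v'-v|\leq1$ or $|v'-v|>1$, and let $Q_1,Q_2$ be the corresponding operators. Both kernels have the usual symmetries.

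\step{Large jumps}. By \eqref{jump}, $\int B_2\,d\sigma\leq C|v-v_*|^{\gamma+2s}\leq C\varphi\varphi_*$. Where $\chi>0$ we have $f=n$, and hence
\[
-Q_2(f,f)\leq-Q_2(n,n)+Cg\varphi\norm{h_-}_{L^1_2}.
\]
The last term contributes at most $C\norm h_{L^1_2}$. Next, $gg_*-nn_*$ is the symmetrization of $h_+(g+n)_*$. Also $(\chi\varphi)'+(\chi\varphi)'_*\leq\varphi+\varphi_*$. Therefore
\begin{align*}
\int\chi\varphi\big[Q_2(g,g)-Q_2(n,n)\big]
&=\frac12\iiint B_2\,h_+(g+n)_*\big[(\chi\varphi)'+(\chi\varphi)'_*-\chi\varphi-(\chi\varphi)_*\big]\\
&\leq\iiint B_2\,h_+g_*\big[(1-\chi)\varphi+\varphi_*\big].
\end{align*}
Since $h_+(1-\chi)\leq\min\{\eps,g\}$, this has the required bound.

\step{Small jumps}. Write $Q_1(g,g)-Q_1(f,f)=Q_1(h,g)+Q_1(f,h)$. In \eqref{car1} the truncation reads $r\tan\frac\theta2\leq1$. In \eqref{car3} it is the weaker condition $r\sin\frac\theta2\leq1$. Using both parts of \eqref{jump}, we get
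\[
|Q_1(h,g)(v)|\leq C\comi v^{-8}\int|h(u)|r^\gamma(1+r^{2s})\,du\leq C\comi v^{-6}\norm h_{L^1_2}.
\]
Thus $\norm{Q_1(h,g)}_{L^1_2}\leq C\norm h_{L^1_2}$. The same comparison of the two truncations gives
\begin{equation}\label{canc}
Q_1(f,1)(v)\leq C\int f(u)r^\gamma du\leq C\comi v\norm f_{L^1_2}.
\end{equation}

Let $k=h\chi-j(h)$, so that $0\leq k\leq\min\{\eps,g\}$. By convexity, $h(v)\chi(v')\leq j(h(v))+k(v')$. Hence
\begin{align*}
\int\chi\varphi\,Q_1(f,h)&=\iiint B_1f_*h\,\big[(\chi\varphi)'-\chi\varphi\big]\\
&\leq\iiint B_1f_*\,j(h)(\varphi'-\varphi)+\int k\varphi\,Q_1(f,1).
\end{align*}
The last integral is handled by \eqref{canc}. Integration in the azimuth gives
\[
\int B_1(\varphi'-\varphi)\,d\sigma=\big(|v_*|^2-|v|^2\big)\int B_1\sin^2\tfrac\theta2\,d\sigma\leq C|v_*|^2 ,
\]
because the integral on the right is at most $C|v-v_*|^\gamma\min\{1,|v-v_*|^{2s-2}\}\leq C$. Finally $f\leq g+h_-$ and $j(h)\leq h_+\leq g$, so
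\[
\int f|v|^2\int j(h)\leq\int g|v|^2\int h_++\int h_-|v|^2\int g\leq C\norm h_{L^1_2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq}]
Put $\varphi=|v|^2+c(x)^2$ and $\norm h_c=\iint|h|\varphi\,dx\,dv$. Since $c$ is Lipschitz,
\begin{equation}\label{wt}
|v\cdot\partial_x\varphi|\leq2c|\nabla c||v|\leq C\varphi .
\end{equation}

\step{Step 1 (Renormalization relative to $G$)}. We integrate \eqref{ren} over constant levels, as in Kruzhkov's method. Let $\psi$ be a smooth probability density supported in $(\eps/4,\eps/2)$. Let $J''=\psi$, with $J=0$ on $(-\infty,0]$. Then $j=J*\psi$ is as in Lemma \ref{kato}. Let $\Phi=\tau(t)\pi(x)\varphi$, where $\tau$ and $\pi$ are nonnegative Lipschitz functions with compact support in $[0,T)$ and in $\Omega\setminus\Sigma$ respectively.

For $k>0$ we apply \eqref{ren} with
\[
\beta(z)=J(k)-J(k-z),\qquad\zeta=\psi(G-k)\Phi .
\]
These test functions are uniformly Lipschitz, have a common compact support, and vanish for large $k$. By Appendix \ref{appren} they are allowed, and the limit in $\eta$ commutes with integration in $k$. The constant $J(k)$ contributes nothing. We have $\int_0^\infty J(k-F)\psi(G-k)\,dk=j(G-F)$, and similarly for $j'$. Integrating in $k$ and using Remark \ref{strong} for $DG$, we obtain
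\begin{multline}\label{rel}
-\iiint j(G-F)D\Phi\leq\iint j(G(0)-F_{\rm in})\Phi|_{t=0}\\
+\lim_{\eta\to0}\iiint\kappa\,j'(G-F)\big[Q_\eta(G,G)-Q_\eta(F,F)\big]\Phi .
\end{multline}

\step{Step 2 (The deficit)}. Fix $(t,x)$ with $x\in\operatorname{supp}\pi$. Rescale $F$ and $G$ as in \eqref{resc}, obtaining $f$ and $g$. By \eqref{two} and \eqref{lip}, $g$ satisfies the hypothesis of Lemma \ref{kato} with a constant $A$ independent of $(t,x)$ and of $\pi$. Since $\varphi=c^2\comi w^2$, the rescaling produces the same factor $c^{2-\gamma}$ in the collision term and in $\int|F-G|\varphi\,dv$. We apply the lemma with $\eps$ replaced by $c^{3+\gamma}\eps\leq\eps$, and get
\[
\int j'(G-F)\big[Q_\eta(G,G)-Q_\eta(F,F)\big]\varphi\,dv\leq C\int|F-G|\varphi\,dv+o(1)\big(1+\norm F_{L^1_2}\big).
\]
Here $C$ does not depend on $\pi$, and $o(1)\to0$ as $\eps\to0$, uniformly in $\eta$, $t$ and $x\in\operatorname{supp}\pi$.

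We insert this in \eqref{rel}, let $\eps\to0$, and let $\tau$ tend to $\one_{[0,t]}$. Then we choose
\[
\pi=\min\{1,(c/r-1)_+\},
\]
multiplied by $\min\{1,(2-|x|/R)_+\}$ if $\Omega=\R^3$. We have $(G-F)_+\leq G$ and $\int G|v|\varphi\,dv\leq Cc^{3-\gamma}$. Together with \eqref{far}, this bounds the terms containing $\nabla\pi$ by $Cr^{2-\gamma}+CR^{-1/2}$. Letting $r\to0$ and $R\to\infty$, and using \eqref{wt}, we get for almost every $t$
\begin{equation}\label{deficit}
\norm{(G-F)_+(t)}_c\leq\norm{G(0)-F_{\rm in}}_c+C\int_0^t\norm{F-G}_c\,dt' .
\end{equation}

\step{Step 3 (The excess)}. We test the local conservation of mass for $F$ and $G$ against $c^2$. We add the energy inequality for $F$ and the energy identity for $G$. With \eqref{wt} this gives
\begin{equation}\label{excess}
\iint(F-G)(t)\,\varphi\,dx\,dv\leq\norm{G(0)-F_{\rm in}}_c+C\int_0^t\norm{F-G}_c\,dt' .
\end{equation}
Since $|F-G|=2(G-F)_++(F-G)$, the estimate \eqref{stab} follows from \eqref{deficit}, \eqref{excess} and Gronwall's lemma.
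\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
Take $\kappa=1$, $\vartheta=(1+\alpha)/2$ and $T=T_0$ in Theorem \ref{gen}. By the upper bound in \eqref{two}, $G(t)$ is bounded near every point with $x\notin\Sigma$ or $v\neq0$. By the lower bound, it is unbounded near every point of $\Sigma\times\{0\}$. This proves (i). Part (ii) follows from Remark \ref{strong} and Theorem \ref{uniq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{whole}]
We use the classical passage to an expanding frame; compare \cite{DR}. Put
\[
\widetilde G(t,x,v)=G(\tau,y,V),\qquad\tau=\frac t{1+Ht}\in[0,1/H).
\]
The map $(x,v)\mapsto(y,V)$ preserves Lebesgue measure, and
\[
\partial_t+v\cdot\partial_x=(1+Ht)^{-2}(\partial_\tau+V\cdot\partial_y),\qquad Q(\widetilde G,\widetilde G)=(1+Ht)^{-3-\gamma}Q(G,G).
\]
The same identity holds for $Q_\eta$. So \eqref{bol} on $[0,\infty)$ is equivalent to \eqref{kap} on $[0,1/H)$, with $\kappa(\tau)=(1-H\tau)^{1+\gamma}$. The change of variables preserves weak solutions, the local conservation laws, and conditions (a) and (c) of Definition \ref{adm}. Condition (b) for \eqref{kap} is the inequality for $|V|^2$.

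Choose $\vartheta$ with $\alpha<\vartheta<1/(2+\gamma)$. Then $(1+\gamma)\vartheta/(1-\vartheta)<1$, and therefore $\int_0^{1/H}E\,d\tau=C/H$. This is at most $T_0$ for large $H$. Theorem \ref{gen} gives the solution. For $s<1/2$, Remark \ref{strong} and Theorem \ref{uniq} give admissibility and uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\rho_0$ satisfies \eqref{rho}, then so does $\rho_r=\max\{1,r\rho_0\}$ for $0<r<1$, with another constant $L$. The sets $\{\rho_r>1\}$ shrink to $\Sigma$ as $r\to0$. The relative entropy of the corresponding datum is at most
\[
C\int_{\{\rho_r>1\}}\rho_0(1+\log\rho_0)\,dx,
\]
which tends to zero. So it suffices to exhibit one $\rho_0$ in each case.

For (i), let $\Sigma$ have upper box dimension $d_0<2$, and choose $1<k<3-d_0$. Take $\rho_0=\max\{1,\operatorname{dist}(x,\Sigma)^{-k}\}$ and $\alpha=1/k$. The $r$-neighbourhood of $\Sigma$ has measure $O(r^{k'})$ for some $k'>k$, so \eqref{rho} holds.

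For (ii), take the same function with $\Sigma=\{0\}$ and $1<k<\min\{3,3/p\}$. By \eqref{two}, the mass density is comparable to $\rho_0\geq1$. The momentum and energy densities are at most $Cc^{1-\gamma}\leq C$.

For (iii), let $\rho_0=|x|^{-3}|\log|x||^{-3}$ near the origin, extended smoothly with values at least $1$. Then \eqref{rho} holds with $\alpha=1/2$. We have $\int_{|v|\leq1}G\,dv\geq\rho_0/C$, and $\rho_0\notin L^p$ for any $p>1$. Hence $G(t)\notin L^p_{\rm loc}$. The last claim follows from the Sobolev embedding.
\end{proof}

\appendix
\section{Some facts on approximate and renormalized solutions}\label{app}

\subsection{The approximate problem}

\begin{lemma}\label{local}
Problem \eqref{appr} has a local nonnegative $C^1$ solution. This solution and its first derivatives are rapidly decreasing in $v$, and also in $x$ if $\Omega=\R^3$. It can be continued within $[0,T)$ as long as $[F]=\sup_{x,v}\comi v^8|F|$ stays bounded.
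\end{lemma}

\begin{proof}
For $m\geq8$ let $\norm F_m=\sup\comi x^m\comi v^m|F|$, omitting $\comi x^m$ on the torus. In every collision one of $|v'|$, $|v'_*|$ is at least $|v|/\sqrt2$. We use \eqref{car1} in the first case and \eqref{car2} in the second. With \eqref{car3} this gives
\[
\norm{\comi v^{-1}Q_\eta^\pm(f,h)}_m\leq C_{\eta,m}\big(\norm f_m[h]+[f]\norm h_m\big).
\]
For $t\leq1$, the semigroup $S(t)h=e^{-\eta\comi v^2t}h(x-tv,v)$ satisfies
\[
\norm{S(t)h}_m+t^{1/2}\norm{\comi vS(t)h}_m\leq C_{\eta,m}\norm h_m .
\]
So Duhamel's formula defines a contraction for short times. Gronwall's lemma with the kernel $t^{-1/2}$ then bounds every norm $\norm F_m$ as long as $[F]$ is bounded.

The derivatives of $F$, first in $x$ and then in $v$, solve linear equations of the same type. They are obtained from difference quotients by the same estimates. To see that $F\geq0$, solve the equation with gain term $Q_\eta^+(|F|,|F|)$ and integrate the loss term along characteristics.
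\end{proof}

\subsection{The renormalized collision operator}\label{appren}
Let $s<1/2$, and let $F$ and $\beta$ be as in Definition \ref{adm}. The decomposition of \cite{AV} reads
\begin{equation}\label{dec}
\beta'(F)Q_\eta(F,F)=\big(F\beta'(F)-\beta(F)\big)Q_\eta(F,1)+Q_\eta(F,\beta(F))+\Gamma_\eta,
\end{equation}
where
\[
\Gamma_\eta=\iint B_\eta F'_*\big[\beta(F)+\beta'(F)(F'-F)-\beta(F')\big]d\sigma\,dv_*\geq0 .
\]
The term $\Gamma_\eta$ increases as $\eta$ decreases. By \eqref{car1} and \eqref{car3}, $Q_\eta(F,1)$ is a multiple of $F*|\cdot|^\gamma$, and the multiple converges as $\eta\to0$.

Let $2s<\varsigma<1$, and let $\zeta$ be supported in $|v|\leq R$. Then
\[
\Big|\int Q_\eta(F,\beta(F))\zeta\,dv\Big|\leq\norm\beta_{L^\infty}\iiint BF_*|\zeta'-\zeta|\leq C_R\norm\beta_{L^\infty}\norm\zeta_{C^\varsigma_v}\norm F_{L^1_2}.
\]
Indeed, the integrand vanishes unless $|v|\leq R$ or $|v'|\leq R$. In the first case we use
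\[
\int B\min\{1,|v'-v|^\varsigma\}\,d\sigma\leq C|v-v_*|^{\gamma+2s}.
\]
In the second case we exchange the velocities before and after the collision and apply \eqref{car1}, which leads to the same integral.

Hence, as $\eta\to0$, the first two terms of \eqref{dec} converge by dominated convergence and the third by monotone convergence. The limit is the renormalized operator of \cite{AV}. For the same reason, the limit commutes with integration in a parameter on which $\beta$ and $\zeta$ depend boundedly.

Inequality \eqref{ren} extends to compactly supported Lipschitz $\zeta\geq0$. To see this, mollify $\zeta$, use convergence in $C^\varsigma$ for the first two terms, and use Fatou's lemma for the third. Finally, \cite{AV} states the inequality for strictly increasing concave $\beta$ with $\beta'(z)\leq C/(1+z)$. Applying it to $\beta(z)+\eps z/(1+z)$ and letting $\eps\to0$ gives \eqref{ren} for our class of $\beta$.

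\end{document}
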